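\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\ep}{\varepsilon}
\newcommand{\dl}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\hd}[1]{\medskip\noindent\textbf{#1}.}
\newcommand{\st}[1]{\smallskip\noindent\textit{#1}.}

\begin{document}
\title{Limit Theorems for Height Fluctuations in\\ Oriented Digital Boiling with General Jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study oriented digital boiling, or the Sepp\"al\"ainen--Johansson model, when the jumps of the height have an arbitrary density on an interval, bounded away from zero. We prove that in every fixed direction the height, centered and normalized, has the GUE Tracy--Widom limit, and that the height profile converges to the Airy process. From a flat substrate the limit is the GOE law. The fluctuations are of order $t^{1/3+o(1)}$, and the limit shape is strictly concave and differentiable. There is no small parameter, and no formula for the distribution or the invariant measures is assumed. The proofs use an identity obtained by shifting a profile one site at a time, a decoupling argument at the point where two geodesics separate, and the Brownian Gibbs property.
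\end{abstract}

\tableofcontents

\section{Introduction}

Gravner, Tracy and Widom \cite{GTW} and Johansson \cite{J1} proved that the height of \textit{oriented digital boiling} (ODB), a model equivalent to one of Sepp\"al\"ainen \cite{S}, fluctuates like the largest eigenvalue of a GUE matrix. Much of the interest of such theorems comes from the belief that the limit is universal. Their proofs, however, break down when the Bernoulli jumps are replaced by almost anything else. The solvable cases are by now understood in depth \cite{MQR,DOV,DV}. For last passage models with a general weight law, the Tracy--Widom limit appears in the literature only for thin rectangles \cite{BS,BM}, where an invariance principle applies. In a fixed direction even the differentiability of the limit shape of the corner growth model is very recent \cite{JRS}.

Here we allow the jumps of ODB to have any density on $[0,1]$ that is bounded below. Random jumps are considered in \cite[\S4, Remark 1]{GTW} for fixed $x$. We treat the regime where $x$ and $t$ are comparable and obtain three results.
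\begin{enumerate}
\item \textit{Limit Shape}: it is strictly concave and continuously differentiable.
\item \textit{GUE Regime}: from a corner, the limit in every direction is the Airy process.
\item \textit{GOE Regime}: from a flat substrate the limit is the GOE law, as conjectured in \cite{GTW} for Bernoulli jumps.
\end{enumerate}

Precise statements open \S3. The argument runs as follows. In \S2 we translate the height profile by one site, moving one value at a time. This operation commutes with the dynamics up to an error located where two geodesics separate. The error has a sign, and its total mass is bounded by a monotone quantity. This gives diffusive bounds on increments, then regularity of the shape and tightness (\S3.1). Next we show that the error is asymptotically independent of everything macroscopic, by planting a standard configuration at the point of separation (\S\S3.2--3.4). It follows that every scaling limit preserves Brownian motion (\S3.5). In \S4 we exchange thin layers of such a limit for layers of the directed landscape.

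Several ideas come from elsewhere. Our identity is a discrete, non-Gaussian relative of the integration by parts of Gu and Quastel \cite{GQ} for the KPZ equation. The comparison of increments follows Cator and Pimentel \cite{CP}. Looking at many scales to find one where a configuration can be modified is in the spirit of Kesten \cite{K} and of Gwynne and Miller \cite{GM}. Comparison of dynamics with a common invariant measure appears in Quastel and Sarkar \cite{QS}, and exchange of layers in Dauvergne and Zhang \cite{DZ}. Formula (\ref{airy}) is a version of an identity of Rains \cite{R}; see also \cite{EJS}. Exact solvability enters only through the properties of the limit objects listed in \S4.

We normalize by the standard deviation and determine its exponent. We do not prove that it is asymptotic to a constant times $t^{1/3}$, and we do not treat the weak ODB of \cite{GTW}.

\section{The Growth Model and a Shift Identity}

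\subsection{Path Description}

Let $\epsilon_{x,t}$ be independent with law $\mu$. We assume throughout that
\begin{equation}\label{ass}
\mu \text{ has a density, supported on } [0,1] \text{ and at least } c_0>0 \text{ there.}
\end{equation}
The height function evolves by
\[ h_{t+1}(x)=\max\{h_t(x-1),\,h_t(x)+\epsilon_{x,t}\}. \]
Attach independent weights $\omega_s(x)$ with law $\mu$ to the sites $(x,s)\in\mathbf Z^2$. A \textit{path} from $(x,s)$ to $(y,t)$ is a sequence $x\le x_{s+1}\le\dots\le x_t\le y$. It \textit{uses} the sites $(x_r,r)$ and has weight $\sum\omega_r(x_r)$. At time $r$ it passes through the points between $x_r$ and $x_{r+1}$. Let $L(x,s;y,t)$ be the largest weight of such a path, and call the maximizer a \textit{geodesic}. For the corner initialization ($h_0(0)=0$ and $h_0=-\infty$ elsewhere) and for the flat one ($h_0\equiv0$ on $\mathbf Z$) we have in law, respectively,
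\begin{equation}\label{odb}
h_t(x)=L(0,0;x,t-x),\qquad h_t(0)=\max_{0\le x\le t}L(0,0;x,t-x).
\end{equation}

Geodesics are almost surely unique, and they are ordered as their endpoints are. By crossing of paths,
\begin{equation}\label{quad}
L(x,s;y',t)-L(x,s;y,t)\ \text{ is nondecreasing in $x$ when } y<y'.
\end{equation}
The model is invariant under a half-turn, so every statement has a \textit{reversed} version. We use the Harris and van den Berg--Kesten (BK) inequalities for monotone events. A \textit{layer} is the set of sites with times in an interval. Integer parts are usually suppressed.

The shape function $\gamma(v)=\lim L(0,0;vm,m)/m$ is concave and nondecreasing. Counting paths shows that it is continuous at $0$ and that $\gamma(v)<1=\gamma(\infty)$. For $\rho>0$ put
\[ j(\rho)=\sup_v\{\gamma(v)-\rho v\},\qquad L^\rho(x,s;y,t)=L(x,s;y,t)-\rho(y-x)-j(\rho)(t-s). \]
A maximizing $v$ is a \textit{speed} of the \textit{slope} $\rho$. Every $v>0$ is a speed of some $\rho>0$. The \textit{flat profile} of slope $\rho$ is
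\[ \max_x\{\rho x+L(x,0;y,t)\}=\rho y+j(\rho)t+A^\rho_t(y),\qquad A_t^\rho(y)=\max_xL^\rho(x,0;y,t). \]
Write $X_t^\rho$ for the maximizing $x$ when $y=0$. The process $A^\rho_t$ is stationary in $y$. Its mean is superadditive in $t$ and is $o(t)$, so it is nonpositive.

Constants $c,C$ are uniform for slopes in a compact subset of $(0,\infty)$. The letter $\xi$ denotes a random variable, changing from line to line, each of whose moments is bounded in the same way.

\subsection{The Shift Identity}

Let $f_0(x)=\rho x$ (flat source), or let $f_0$ be $0$ for $x\ge0$ and $-\infty$ otherwise (point source). Fix endpoints $y_1<\dots<y_k$ at time $t$ and put
\[ f_s(y)=\max_x\{f_0(x)+L(x,0;y,s)\},\qquad g^i_s(x)=L(x,s;y_i,t). \]
The function $f_s$ is nondecreasing and each $g_s^i$ is nonincreasing. With $s$ given, let $H_i(\ph)=\max(\ph+g^i_s)$ for a function $\ph$ on $\mathbf Z$. Thus $H_i(f_s)=f_t(y_i)$.

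To \textit{sweep} $\ph$, go through the sites $x$ from left to right and move the value at $x$ continuously from $\ph(x)$ to $\ph(x+1)$. The vector $H=(H_1,\dots,H_k)$ then traces a polygonal curve, and only finitely many moves matter. Let $I_s(\beta)$ be the integral of $\beta$ along the sweep of $f_s$. We take
\[ \beta=W(H)\,dH_i\quad\text{or}\quad \beta=\psi(Z)\,|dZ|,\qquad Z=H_l-H_i, \]
with $W$ smooth and $\psi\ge0$. In the second case a move that lowers a value is counted negatively. At $s=t$ the curve moves $H_1,H_2,\dots$ in turn from $f_t(y_i)$ to $f_t(y_i+1)$.

Now let $\ph=f_{s-1}+\omega_s$, and split the site $x$ in two:
\[
\ph^x_{u,u'}(x')=\begin{cases}\ph(x'+1),&x'<x-1,\\ f_{s-1}(x)+u,&x'=x-1,\\ f_{s-1}(x)+u',&x'=x,\\ \ph(x'),&x'>x.\end{cases}
\]
For $i<l$ let $\Sigma_x$ be the set of $(u,u')$ for which $H_i$ is attained only at $x-1$ and $H_l$ only at $x$. Since $g^l_s$ is nonincreasing, $u<u'$ on $\Sigma_x$. Let $E_s$ denote the expectation over $\omega_s(\cdot)$ and define the positive functional
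\[ \Theta^{il}_s[W]=E_s\sum_x\iint_{\Sigma_x}W\big(H(\ph^x_{u,u'})\big)\,\mu[0,u]\,\mu[u',1]\,du\,du'. \]

\hd{Lemma 1} We have
\begin{align}
E_s(I_s-I_{s-1})(W\,dH_i)&=\sum_{l>i}\Theta_s^{il}[\partial_lW]-\sum_{l<i}\Theta_s^{li}[\partial_lW],\label{id}\\
E_s(I_s-I_{s-1})(\psi(Z)|dZ|)&\ge2c_0\,\Theta_s^{il}[\psi(Z)]\qquad(i<l).\label{tv}
\end{align}

\hd{Proof} Write $f=f_{s-1}$. The vector $H$ is unchanged when a function is replaced by its running maximum, and $f_s$ is the running maximum of $\ph$. During the move at $x$ in the sweep of $\ph$, the running maximum changes only at $x$, where it goes from $f_s(x)$ to $f_s(x+1)$. So $I_s$ is the integral along the sweep of $\ph$. Since $f$ stays nondecreasing during its sweep, $I_{s-1}$ is obtained by sweeping $f$, adding $\omega_s$, and computing $H$ with $g_s$.

In the move at $x$ of this second sweep, replace $\omega_s(x')$ by $\omega_s(x'+1)$ for $x'<x$, and replace $\omega_s(x)$ by an independent copy $b$. This does not change $E_s$. The two moves at $x$ now have the same values away from $x$. In the first, the value at $x$ goes from $f(x)+\omega_s(x)$ to $f(x+1)+\omega_s(x+1)$. In the second it goes from $f(x)+b$ to $f(x+1)+b$. Subtract, and group the two leftover pieces that involve $f(x)$. With $a=\omega_s(x)$ they form the path $(b,a)\to(a,a)\to(a,b)$ in the $(u,u')$ plane. Now $\ph^x_{u,u'}$ involves neither $a$ nor $b$, so we may symmetrize:
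\[ E_s(I_s-I_{s-1})(\beta)=\tfrac12\sum_xE_s\oint\beta. \]
The integral is clockwise around the square $[m,M]^2$, where $m=a\wedge b$ and $M=a\vee b$.

Almost everywhere each $H_i$ is locally a constant, or $u$ or $u'$ plus a constant. By (\ref{quad}), for $i<l$ the form $dH_i\wedge dH_l$ equals $du\wedge du'$ on $\Sigma_x$ and vanishes elsewhere. The square contains a given point with $u<u'$ with probability $2\mu[0,u]\mu[u',1]$. So Green's theorem gives (\ref{id}).

For (\ref{tv}), note that $Z$ is monotone on each side of the square, and that $H$ depends only on $u$ where $u\ge u'$. Hence the right side contributes nothing, and on the bottom side $Z$ returns from $Z(M,M)$ to $Z(m,m)$. Therefore $\oint\beta$ is twice the integral of $\psi$ over the values that $Z$ takes on both the left and the top side. Raising $u$ and $u'$ by the same amount preserves membership in $\Sigma_x$ and the value of $Z$. So every value taken on the part of the left side in $\Sigma_x$ is also taken on the top side. On that part $dZ=du'$, so
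\[ \oint\beta\ge2\int_m^M1_{\Sigma_x}(m,u')\,\psi(Z(m,u'))\,du'. \]
Averaging over $m,M$ and using $\mu(du)\ge c_0\,\mu[0,u]\,du$ on $[0,1]$ gives (\ref{tv}).

\subsection{Two Consequences}

\hd{Lemma 2} For $|\la|\le c$ and all $t,r\ge0$ we have $E\exp\{\la(A^\rho_t(r)-A_t^\rho(0))\}\le e^{C\la^2r}$. Hence, by chaining, for each $0<\eta\le1$,
\begin{equation}\label{cone}
|A^\rho_t(x)-A^\rho_t(0)|\le\xi/\eta+\eta|x|\quad\text{for all }x.
\end{equation}

\hd{Proof} Take the flat source and the endpoints $0$ and $r$. Let $m_r=Ee^{\la(f_t(r)-f_t(0))}$, and sum (\ref{id}) over $s$ for $\beta=\la e^{\la Z}dH_1$. We have $EI_t=m_r-m_{r-1}$. In the sweep at time $0$ both $H_i$ increase by $\rho$, so $EI_0\le(\la\rho+C\la^2)m_r$. Thus
\[ m_r-m_{r-1}\le(\la\rho+C\la^2)m_r+\la^2\sum_sE\Theta_s[e^{\la Z}]. \]
For $\beta=e^{\la Z}|dZ|$ we have $I_0\ge0$ and $EI_t=2(m_r-m_{r-1})/\la$. So by (\ref{tv}) the last term is at most $\la(m_r-m_{r-1})/c_0$. It follows that $m_r\le e^{\la\rho+C\la^2}m_{r-1}$.

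\hd{Lemma 3} Let $L_x=L(0,0;x,t)$, let $\phi\ge0$ be smooth and nondecreasing, and let $\Phi'=\phi$. For $x\ge r\ge1$,
\[ E\big[\phi(L_{x+1})(EL_{x+1+r}-L_{x+1})\big]\le r\,E\big[\Phi(L_{x+1})-\Phi(L_x)\big]\le E\big[\phi(L_x)(L_x-EL_{x-r})\big]. \]

\hd{Proof} Take the point source, index $H$ by the endpoints $y\in[x-r,x+r]$, and let $\beta_y=\phi(H_x)dH_y$. The sweep at time $0$ raises only the value at $-1$. By (\ref{quad}), $I_0(\beta_y)$ is nonincreasing in $y$. So for $y<x$, (\ref{id}) gives
\[ EI_t(\beta_y)\ge EI_0(\beta_y)\ge EI_0(\beta_x)=EI_t(\beta_x)=E[\Phi(L_{x+1})-\Phi(L_x)], \]
and for $y>x$ the inequalities are reversed. Now $I_t(\beta_y)$ equals $\phi(L_x)(L_{y+1}-L_y)$ for $y<x$ and $\phi(L_{x+1})(L_{y+1}-L_y)$ for $y>x$. Sum over $y$ on each side of $x$ and apply the Harris inequality.

\section{Limit Theorems}

Let $F_2$ and $F_1$ be the GUE and GOE Tracy--Widom distribution functions, and let $\mathcal A$ be the Airy$_2$ process. For $v>0$ define $\sigma_m=\sigma_m(v)$ by
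\[ \sigma_m^2=\mathrm{Var}\,L(0,0;vm,m)\big/\mathrm{Var}(F_2). \]

\hd{Theorem} Assume (\ref{ass}).
\begin{enumerate}
\item[(1)] \textit{Limit Shape}: $\gamma$ is strictly concave and continuously differentiable on $(0,\infty)$.
\item[(2)] \textit{GUE Regime}: Fix any $v>0$, let $x=[vm]$ and $t=m+x$, and let $m\to\infty$. Then $\sigma_m=m^{1/3+o(1)}$, and for the corner initialization
\[ P\left(\frac{h_t(x)-m\gamma(v)}{\sigma_m}\le s\right)\to F_2(s), \]
with convergence of all moments. Moreover there are $\ell_m=m^{2/3+o(1)}$ such that
\[ \frac{L(0,0;vm+y\ell_m,m)-m\gamma(v)-\gamma'(v)\,y\ell_m}{\sigma_m}\to\mathcal A(y)-y^2 \]
in law, uniformly on compact sets of $y$.
\item[(3)] \textit{GOE Regime}: Let $\rho$ solve $j(\rho)=\rho$, let $v$ be its speed and let $m=[t/(1+v)]$. For the flat initialization, as $t\to\infty$,
\[ P\left(\frac{h_t(0)-\rho t}{\sigma_m}\le s\right)\to F_1(2^{2/3}s). \]
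\end{enumerate}

Part (1) is proved in \S3.1. The proof of (2) and (3) ends in \S4.

\subsection{The Limit Shape and the Scales}

Let $\Delta(\rho,\dl)$ be the mass that the measure $j''$ gives to $[\rho-\dl,\rho+\dl]$. It is the length of the interval of speeds of these slopes. We always take $\dl$ small.

\hd{Lemma 4} Let $v$ be a speed of $\rho$ and $\Delta=\Delta(\rho,\dl)$. For $|\rho'-\rho|\le\dl/2$ and all $t,p\ge1$,
\[ \|A_t^{\rho'}(0)\|_p\le C_p(\dl^{-1}+\sqrt{t\Delta}),\qquad\|X_t^{\rho'}+vt\|_p\le C_p(\dl^{-2}+t\Delta). \]

\hd{Proof} For $|\rho'-\rho|<\dl$ put $d=\dl-|\rho'-\rho|$ and $b=d^{-1}+\sqrt{t\Delta}+\ep t$. Let $M\ge1$ be the least number with $\|A_t^{\rho'}(0)\|_p\le Mb$ for all $t$ and $\rho'$. It is finite because $|A_t|\le t$. The flat profile at $0$ is convex in the slope, with derivative $X_t$. Taking difference quotients with step $d/4$, we get for all slopes within $d/4$ of $\rho'$
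\[ \|X_t+vt\|_p\le w:=t\Delta+16Mb/d. \]
We show that $\|A^{\rho'}_t(0)\|_p\le C\sqrt w$. Since $\sqrt w\le5\sqrt M\,b$, this gives $M\le C$, and we let $\ep\to0$.

Let $\pi(a)=P(A_t(0)\ge a)$, $\la\ge1$ and $y=\la^{3/2}w$. Except with probability $C\la^{-3p/2}$, the flat geodesics to $0$ and $y$ start at different points, and $|A_t(y)-A_t(0)|\le\la\sqrt w$. Flat geodesics with different starting points use disjoint sites. So the BK inequality gives
\[ \pi(a+\la\sqrt w)\le\pi(a)^2+C\la^{-3p/2}. \]
Iterate this $k$ times upward and downward from the median. The probability of a deviation $k\la\sqrt w$ from the median is then at most $2(2/3)^k+C\la^{-3p/2}$. With $k=\la^{1/4}$ we obtain $\|A_t-EA_t\|_p\le C\sqrt w$.

For the mean, write $A_{2t}(0)=\max_x\{A_t(x)+L^{\rho'}(x,t;0,2t)\}$ and apply (\ref{cone}) around $-vt$ with $\eta=w^{-1/2}\le d/4$. With tildes referring to the times $(t,2t]$, this gives
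\[ A_{2t}(0)\le A_t(-vt)+\xi/\eta+\tilde A_t(0)+\eta\max_\pm|\tilde X_t^{\rho'\pm\eta}+vt|. \]
Thus $EA_{2t}\le2EA_t+C\sqrt w$. Doubling $t$ at most doubles $w$, and $EA_t=o(t)$. Hence $0\ge EA_t\ge-C\sum_k2^{-k}\sqrt{2^kw}\ge-C\sqrt w$.

\hd{Lemma 5} $\Delta(\rho,2\dl)\le C\Delta(\rho,\dl)$.

\hd{Proof} Put $\ell=\dl^{-2}$, $\la_0=24\dl/\rho^2$ and
\[ U(T)=E\exp\Big\{7\la_0\max_{|x|\le\ell,\,y}L^\rho(x,0;y,T)\Big\}. \]
We bound the growth rate of $U$ from both sides.

\st{Lower bound} Let $[v_-,v_+]$ be the speeds of $[\rho-2\dl,\rho+2\dl]$, and assume $v_-<v_+$. Define $x,r$ by $x\pm r=v_\pm T$. For large $T$ we have $EL^\rho(0,0;y,T)\ge-5\dl r$ whenever $|y-x|\le r+1$. Suppose that $\log Ee^{\la L^\rho(0,0;y,T)}$ has derivative at most $\dl r$ at $\la_0$ for both $y=x$ and $y=x+1$. With $M_y=Ee^{\la_0L_y}$, Lemma 3 gives
\[ \la_0(\rho-6\dl)M_{x+1}\le M_{x+1}-M_x\le\la_0(\rho+6\dl)M_x. \]
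This forces $12\dl\ge\la_0(\rho^2-36\dl^2)$, which is false. So for one of the two values of $y$ this convex function has derivative at least $-5\dl r$ at $0$ and at least $\dl r$ at $\la_0$. Therefore
\[ \log U(T)\ge\la_0\dl r\ge c\,\dl^2\Delta(\rho,2\dl)\,T. \]

\st{Upper bound} Let $v$ be a speed of $\rho$ and let $T_0\Delta(\rho,\dl)\le\ell$. Let $\sigma$ be the first time $s$ at which
\[ \max_{|x|\le\ell,\,y}\{L^\rho(x,0;y,s)+\dl|y-vs|/4\}\ge K/\dl. \]
We claim that for a suitable constant $K$ and every $N$, $\eta:=P(\sigma\le T_0/N)\le1/N$.

Suppose not. At time $\sigma$ some path has $L^{\rho'}\ge(K-2)/\dl$ for one of $\rho'=\rho\pm\dl/4$. Fix the more likely sign. Divide $[0,T_0]$ into $N$ blocks starting at times $s_i$, and translate the event to $(vs_i,s_i)$. By Lemmas 2 and 4, with probability at least $1/2$ all points within $\ell$ of $(vs_i,s_i)$ are reached from $[-C\ell,C\ell]\times\{0\}$ with $L^{\rho'}\ge-C/\dl$. With conditional probability at least $1/2$ the path continues from the stopping time to time $T_0$ with $L^{\rho'}\ge-C/\dl$. We get $N$ events of probability at least $\eta/8$, contained in independent events of probability $\eta$. By the second moment method their union has probability at least $1/128$. On it the reversed $A_{T_0}^{\rho'}$ exceeds $(K-C)/\dl$ somewhere in $[-C\ell,C\ell]$. For large $K$ this contradicts Lemmas 2 and 4.

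Up to time $\sigma'=\sigma\wedge(T_0/N)$ we have $L^\rho(x,0;y,s)\le(K+1)/\dl-\dl|y-vs|/4$. Restart at time $\sigma'$ from each interval of length $\ell$ and sum. This gives
\[ U(T)\le C_1\big(1+E[U(T-\sigma');\,\sigma'\le T]\big), \]
with $C_1$ independent of $N$. Take $N=4C_1$ and $\kappa=N\log N/T_0$. Then $C_1Ee^{-\kappa\sigma'}\le1/2$, and by induction $U(T)\le2C_1e^{\kappa T}$. So $\dl^2\Delta(\rho,2\dl)\le C/T_0$. Taking $T_0$ as large as allowed proves the lemma.

\medskip
Thus $j''$ is a nonzero, locally doubling measure. Such a measure charges every interval, has no atoms, and satisfies
\begin{equation}\label{power}
c(\dl/\dl')^{C}\le\Delta(\rho',\dl)/\Delta(\rho,\dl')\le C(\dl/\dl')^{c}\qquad(\dl\le\dl',\ |\rho'-\rho|\le\dl').
\end{equation}
So $j$ is strictly convex and $C^1$, and part (1) of the Theorem follows by duality.

Fix $\rho$, with speed $v$. At \textit{scale} $\dl$ the units of height, length and time are $\dl^{-1}$, $\dl^{-2}$ and $\tau(\dl)=\dl^{-2}/\Delta(\rho,\dl)$, and the frame moves with speed $v$:
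\[ \M_\dl(x,s;y,t)=\dl\,L^\rho(\dl^{-2}x+v\tau s,\,\tau s;\ \dl^{-2}y+v\tau t,\,\tau t). \]
We use these units from now on and often write $\M$ for $\M_\dl$. The scaled slope $\la$ means $\rho+\la\dl$. The scale with time unit $u\le1$ has length unit $w(u)$ and height unit $\sqrt{w(u)}$, where $cu^{1-c}\le w(u)\le Cu^c$ by (\ref{power}).

\hd{Lemma 6} Fix $\ep>0$. Uniformly in $\dl$, the following hold.
\begin{enumerate}
\item[(a)] Fix $s,t$ with $t-s$ in a compact subset of $(0,\infty)$. On $|x|,|y|\le a$, where $1\le a\le\dl^{-c}$, the supremum and the H\"older-$(\frac12-\ep)$ norm of $\M(\cdot,s;\cdot,t)$ are at most $a^C\xi$.
\item[(b)] Fix $\la,T$. Simultaneously for all $x,y$ and $0\le s\le t\le T$,
\[ \M(x,s;y,t)\le\xi(1+|x|)^\ep-\la|y-x|,\qquad\M(x,s;x,t)\ge-\xi(1+|x|)^\ep. \]
\item[(c)] Fix $q$ and times with $0<s_2-s_1\le2$ and $q/2\le s_3-s_2\le2q$. A \textit{$\la$-turn} is a geodesic through points $(x_i,s_i)$ with $|x_1|\le\la/4$, $|x_2|\ge\la$ and $|x_3|\le\la q/40$. For $\la\le\dl^{-c}$ one exists with probability $O(\la^{-p})$, for every $p$.
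\end{enumerate}

\hd{Proof} By (\ref{power}), for $1\le|\la|\le c/\dl$ the slope $\la$ has scaled speed $v_\la$ of the opposite sign, with $c|\la|^c\le|v_\la|\le C|\la|^C$. By Lemma 4, over a bounded time a flat geodesic of this slope starts within $\xi|v_\la|^{1-c}$ of the point predicted by its speed. If the flat geodesic to $y$ starts to the right of $x$, then by (\ref{quad}) the increments of $\M(x,s;\cdot,t)$ to the right of $y$ are at most those of the flat profile. There is a symmetric lower bound.

(a) For $Ca^C\le\la\le c/\dl$ the increments therefore lie between those of the flat profiles of slopes $\pm\la$, except with probability $O(\la^{-p})$. Beyond this range we use that $\M$ is bounded by a power of $1/\dl$. Lemma 2 and Kolmogorov's criterion give the H\"older bound in $y$, and by reversal in $x$. The value of $\M$ differs from that of the flat profile by an increment in $x$, so Lemma 4 bounds the supremum.

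(b) Compare with reversed flat profiles at the scale $u$ and take a union bound. For any fixed $\la'$ this shows that, on all dyadic time intervals of all lengths $u$,
\[ \M\le u^c(\xi+|x|)-\la'|y-x|. \]
In the same way (a) gives $\M\ge-u^c(\xi+|x|)$ when $y=x$. For intervals of boundedly many steps both bounds are trivial. Any interval is a union of dyadic ones, at most two of each length. Summing with $\la'=\la+C$ proves (b) for $|x|\le1$. Stationarity and another union bound give the rest.

(c) Say $x_2>0$. Bound the increments of $\M(x_1,s_1;\cdot,s_2)$ on $[\la/2,\infty)$ by the flat profile of speed $\la/10$. Bound those of $\M(\cdot,s_2;x_3,s_3)$ by the reversed flat profile of speed $\la/20$. Both comparisons hold except with probability $O(\la^{-p})$. By (\ref{power}) the two slopes add to at most $-c\la^c$. So by (\ref{cone}) the path through $\la/2$ is better than the one through $x_2$, except with probability $O(\la^{-p})$.

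\medskip
We record some consequences. Nearly optimal paths between points of a compact set stay within distance $\xi$ of it. By (b) at a smaller scale, in a layer of thickness $u$, with $w=w(u)$,
\begin{equation}\label{thin}
\M(x,s;y,t)\le\xi w^{1/2-\ep}(1+|x|)^\ep-|y-x|/\sqrt w,\qquad\M(x,s;x,t)\ge-\xi w^{1/2-\ep}(1+|x|)^\ep.
\end{equation}
Call a layer \textit{$\ep$-quiet} if within it
\[ \M(x,s;y,t)\le\ep(1+|x|)-|y-x|/\ep,\qquad\M(x,s;x,t)\ge-\ep(1+|x|). \]
From (\ref{thin}) and (a) we get, for every $p$:
\begin{quote}
(T) Except with probability $O(u^p)$, a layer of thickness $u$ is $u^c$-quiet. On $|x|\le\xi$ it changes a profile that is H\"older as in (a) by at most $w^{2/5}$, and optimal paths to or from that profile move at most $w^{1-\ep}$ in it.
\end{quote}
In particular $\M_\dl$ is tight for locally uniform convergence on $\{s<t\}$. Every limit is continuous and translation invariant, has independent layers, satisfies (a) and (b), and obeys $\M(x,s;z,u)=\max_y\{\M(x,s;y,t)+\M(y,t;z,u)\}$.

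\subsection{Spikes and Gates}

Fix a window $[-n,n]$ and a point $x_0$ with $|x_0|\le n-1$. A layer is a \textit{spike} of height $a$ at $x_0$, with tolerance $\ep$, if two conditions hold. First, within it
\[ \M(x,s;y,t)\le a1_{\{|x-x_0|\le\ep\}}+\ep(1+|x|)-|y-x|/\ep. \]
Second, it can be crossed from $x_0$ to $x_0$ with weight at least $a-\ep$, and from $x$ to $x$ with weight at least $-\ep$ whenever $|x|\le n-1$ and $|x-x_0|\ge1/2$. A spike is a \textit{gate} if there is a site, its \textit{pivot}, used by every geodesic within the layer that starts in $[-n,n]$ and has weight at least $2a/3$.

\hd{Lemma 7} Fix $a\ge1$, a small $\ep$, and then a sufficiently small $u$. A layer of thickness $u$ is a gate of height $a$ at $x_0$ with probability bounded below, uniformly for small $\dl$.

\hd{Proof} It suffices to argue along a subsequence on which $\M_\dl$ converges. We take $x_0=0$.

\st{The upper tail} Let $X$ be the limit of $\M_\dl(0,0;0,1)$. Apply Lemma 3 with $t=\tau$, $r=\dl^{-2}$ and $\phi(L)=\ph(\dl(L-\tau\gamma(v)))$, where $\ph'$ has compact support. Average over $\dl^{-1/2}$ consecutive sites $x$ starting at $v\tau$. By Lemma 6(a), $L_x$ grows at rate $\rho+o(1)$ across these sites, and $EL_{x\pm r}$ is within $C/\dl$ of the tangent line. The two outer terms of Lemma 3 give in the limit
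\[ \rho^2E\ph'(X)\le E[\ph(X)(2X+C)]. \]
Approximating exponentials, we get $Ee^{\la X}\ge e^{c\la^2-C\la}$ for $\la>0$. So $X$ is unbounded above, and its tail is not doubly exponential.

\st{Spikes} Let $u$ be so small that the layer is likely to be much quieter than $\ep$. Choose $r$ so small that moving the endpoints of a crossing of thickness $u/3$ by $4r$ costs much less than $\ep$. Consider a far thinner layer. At any tiny scale, a unit of height is gained in a unit of time, within a bounded number of length units, with probability bounded below. Stack such events. Since a unit of time is much smaller than a unit of height, with probability bounded below some path in the strip $|x|\le r$ has weight at least $a$. Independently, the paths avoiding the strip are so quiet that passing between $|x|=r$ and $|x|=2r$ costs more than $a+1$.

Subdivide this layer so finely that all parts are much quieter than $\ep$, except with much smaller probability. Take a minimal union of consecutive parts in which some path inside $|x|\le2r$ has weight at least $a$. In it no such path has weight above $a+\ep/4$, and one that crosses it has weight at least $a-\ep/4$. Some deterministic union has these properties with probability bounded below. Placed between two quiet layers, it forms a spike.

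\st{Pivots} At unit scale let $S=\max_{x,y}\{\M(x,0;y,1)-|x|-|y|\}$, and let $\pi(b)$ be the limiting probability of $S\ge b$. Choose $K$ so that with probability $1/2$, for all $|x|\le1$ and all $y$, a unit layer has $\M(x;y)\le K-|y|$ and $\M(x;0)\ge-K$. As $\pi$ is not doubly exponential, $\pi(b+4K+2)>\pi(b)^2$ for some $b$. So by the BK inequality the following has probability bounded below: $S\ge b+4K+1$, and no two paths using disjoint sites both have penalized weight at least $b$.

Let $S$ be attained at $(x^*,y^*)$. Put a layer as above, centered at $x^*$, before this one, and a reversed one, centered at $y^*$, after it. Every geodesic through the three layers from $x^*+[-1,1]$ to $y^*+[-1,1]$ has a middle part of penalized weight at least $S-4K$. So the leftmost and the rightmost of these geodesics share a site, and by ordering all of them use it. Halving the two windows, we may take them deterministic.

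Now use these three layers at a tiny scale, where they are also quiet. Precede and follow them by spikes of height $a/2$ and much smaller tolerance, placed at the centers of the two windows. Pad with a quiet layer. A path of weight $2a/3$ must use both spikes, and so passes through both windows. The result is a gate.

\subsection{Where Two Geodesics Separate}

Take initial data $f$ at time $0$ and two sets of terminal data $g^1,g^2$ at time $T$. For a point $z$ let $f(z)$ be the best value up to $z$ and $g^i(z)$ the best value from $z$ on. Let $H_i$ be the optimum, $e_i=H_i-f-g^i\ge0$ the \textit{slack}, and $D=g^2-g^1$. Define
\[ \Gamma(s)=\min\{(e_1\wedge e_2)(x,s):\ e_1(x,s)\ne e_2(x,s)\},\qquad\Lambda(s)=\min_x(e_1\vee e_2)(x,s). \]
Equivalently, $\Gamma(s)$ is the least $a$ such that $D(\cdot,s)$ is not constant on $\{e_1\wedge e_2\le a\}$. Slacks at an earlier time are obtained from later ones by adding a common nonnegative cost and minimizing. Hence $\Gamma$ \textit{is nonincreasing}.

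\subsubsection{Planting}

Consider a \textit{box} $[-n,n]\times[1,2]$ in the units of some smaller scale. Let $\alpha=f(0,1)$ and $\beta_i=g^i(0,2)$. Call the box \textit{open} if $|g^i-\beta_i|\le K$ on its top side and if paths that use no site of the box have value
\begin{itemize}
\item at most $\alpha+K$ from the source to the box,
\item at most $\beta_i+K$ from the box to the terminal data $g^i$,
\item at most $\alpha+\beta_i+K$ from the source to $g^i$.
\end{itemize}

We shall prescribe events $G$ in the layer $[1,2]$. In them, upper bounds refer to all paths. Everything else (lower bounds, moduli of continuity, pivots) refers to paths inside the box. Given all other weights, both $G$ and openness are then decreasing in the weights of the layer outside the box. Openness does not depend on the weights in the box. So the Harris inequality gives, for any event $\Phi$ determined outside the layer,
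\begin{equation}\label{plant}
P(\Phi,\text{ open},\,G)\ge c\,P(\Phi,\text{ open}),
\end{equation}
where $c$ is a lower bound for the conditional probability of $G$.

The constants are chosen in the order $n_0,n,K$, with $n_0$ given by Lemma 8. We take $n$ and then $K\ge n$ so large that a layer of thickness between $1/2$ and $1$ is \textit{ordinary} with probability at least $1/2$. This means that $\M\le K+|x|$ in it, that crossing values between points of $[-n_0-2,n_0+2]$ lie in $[-K,K]$, and that such crossings lose at least $1$ by leaving $[-n+1,n-1]$.

The \textit{simple planting} is a gate of height $100K$ at $0$ followed by an ordinary layer. Suppose that it occurs in an open box. Cutting a path at its first and last use of the box shows that
\[ \alpha+\beta_i+99K-1\le H_i\le\alpha+\beta_i+104K+1, \]
and that every path with slack at most $10K$ collects two thirds of the gate. So if $e_1\wedge e_2\le10K$ at a point at time $1$, both geodesics from that point use the pivot and $e_1=e_2$ there. Hence
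\begin{equation}\label{simple}
\Gamma(1)\ge10K.
\end{equation}
In a given layer the simple planting can occur for at most one box with integer center.

\subsubsection{Regular Levels}

Fix a large integer $q$. \textit{Level} $k$ is the scale with time unit $q^{-k}$ and length unit $w_k=w(q^{-k})$. Its layers lie between consecutive multiples of $q^{-k}$.\footnote{We round $\tau$ to a multiple of a slowly growing power of $q$, and take the boxes of one level to be lattice translates of each other.} For $z=(x,s)$ let $s_k$ be the second multiple of $q^{-k}$ after $s$, and let $x_k$ be the multiple of $w_k$ nearest to $x$. In level $k$ units with origin $(x_k,s_k)$, the \textit{box of $z$} is $[-n,n]\times[1,2]$. Fix a compact terminal window at time $T$. Call level $k$ \textit{regular} for $z$ if
\begin{itemize}
\item every geodesic from $z$ to the terminal window stays in $[-n_0,n_0]$ during $[0,3]$;
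\item $|\M|\le K/4$ between points of $[-n,n]\times[0,3]$ whose times differ by at least $1$.
\end{itemize}

If the level is regular and $e_1(z),e_2(z)\le1$, the box of $z$ is open. Indeed, let the geodesic from $z$ to $g^i$ pass through $z'$ at time $0$ and $z''$ at time $3$. Then $H_i\le f(z')+g^i(z'')+K/4+1$, while on the box $f\ge f(z')-K/4$ and $g^i\ge g^i(z'')-K/4$. Since $f+g^i\le H_i$, the slack and the oscillations of $f$ and $g^i$ on the box are at most $K$.

\hd{Lemma 8} Given $\ep$, the constants $n_0,n,K$ can be chosen as follows. For any terminal window, any compact set of points before time $T$, all large $N$ and then all small $\dl$, with probability $1-\ep$ every $z$ in the set has at most $\ep N$ irregular levels $k\le N$.

\hd{Proof} We may assume that all the geodesics stay in a compact set. Let $m_k$ be the distance of one of them from $x_k$ at time $s_k$, in level $k$ units. Let $T_k$ be the largest $\la=2^i\le C/w_k$ for which there is a $\la$-turn around $x_k$ at the times $s_{k+1},s_k,s_{k-1}$, or $100$ if this is larger. We have $cq^c\le w_{k-1}/w_k\le Cq^{1-c}$. So for large $q$, $m_{k\pm1}\le2m_k$ implies $m_k\le2T_k$.

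Apply this at the level $l\le2N$ that maximizes $2^{-|k-l|}m_l$. At the coarsest available level $m_l$ is bounded, and $m_{2N}\le2^N$ by (T). Hence for $k\le N$, apart from boundedly many $k$,
\[ m_k\le\max_{l\le2N}2^{1-|k-l|}T_l. \]
The number of $k$ for which the right side exceeds $4\la_0$ is at most $C\sum_l\log^+(T_l/\la_0)$.

There are at most $q^{CN}$ possible sequences $(x_k,s_k)_{k\le2N+1}$. For each of them, the $T_l$ with $l$ of one parity are independent. By Lemma 6(c), given $p$ we have $E(1\vee T_l/\la_0)^p\le2$ for large $\la_0$. Take $p$ large. Markov's inequality and a union bound show that, for all $z$, we have $m_k,m_{k-1}\le4\la_0$ for all but $\ep N/2$ levels.

Given these two bounds, regularity follows from an event in the layer $[s_k,s_{k-1}]$. By Lemma 6 its probability is as close to $1$ as we wish if $n_0$ and $K$ are large. These layers are disjoint, so the same union bound finishes the proof.

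\hd{Lemma 9} Let the data be arbitrary on a fixed compact window and $-\infty$ outside it. Fix $0<s<T$. Then
\[ \lim_{\eta\to0}\ \limsup_{\dl\to0}\ \sup_{\text{data}}\ P\big(\Gamma(s)\le\eta,\ \Lambda(s)\le\eta\big)=0. \]

\hd{Proof} Fix $\ep$. On the event, let $z$ attain $\Lambda(s)$. With high probability it lies in a compact set. By Lemma 8, for large $N$ at least half of the levels $k\le N$ are irregular for $z$ with probability at most $C\ep$. Take such a large $k$, write $w=w_k$, and let $\eta\le\sqrt w$. Let $s'<s''$ be the bottom and top times of the box; they are deterministic.

Let $\Phi$ be the event that, given the weights outside $[s',s'']$, the probability of $\Gamma(s'')>w^{1/4}$ is at most $w$. Resampling that layer leaves $D(\cdot,s'')$ unchanged. By (T) it changes $\Gamma(s'')$ by at most $w^{1/3}$, except with probability $O(w^2)$. So $P(\Gamma(s'')\le\eta,\ \Phi^c)=O(w)$. Apply (\ref{plant}) and (\ref{simple}) and sum over the boxes in the layer. The probability in the lemma is at most
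\[ C\ep+C_\ep\big(P(E_k)+w_k\big),\qquad E_k=\{\Gamma(s')\ge w_k^{1/2},\ \Gamma(s'')\le w_k^{1/4}\}. \]
If $l$ is much larger than $k$, the layer of level $l$ comes before that of level $k$, and $w_l^{1/4}<w_k^{1/2}$. Since $\Gamma$ is nonincreasing, $E_k$ and $E_l$ are disjoint. Using a rapidly increasing sequence of values of $N$, we find as many such levels as we like. One of them has $P(E_k)+w_k\le\ep/C_\ep$.

\subsubsection{The Junction}

A \textit{problem} consists of a flat source of fixed scaled slope and two endpoints at an integer time $T$, converging to distinct limits as $\dl\to0$. Its \textit{junction} $J$ is the first time at which $\Gamma=0$. The two geodesics agree before $J$ and differ afterwards. Restricting the source to a large window rarely matters, so Lemma 9 applies. It gives two facts, both as $\dl\to0$.
\begin{enumerate}
\item[(J1)] $P(J\le T/2)$ is small for large $T$. Indeed, at the scale where $T$ is the time unit the endpoints are close, so $\Lambda$ is small at the middle time.
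\item[(J2)] For fixed $s\in(0,T]$, $P(s-u\le J\le s)$ is small for small $u$. Indeed, if $\Lambda(s)>\eta$ or $s=T$, the geodesics are already apart at time $s-u$.
\end{enumerate}
Call a box \textit{forked} if it is open and $D(n_0,2)-D(-n_0,2)\ge\eta$ in its own units.

\hd{Lemma 10} Given $\ep$ there is $\eta>0$ with the following property. Suppose that a problem has $P(J\le T/2)\le\ep$. For large $N$, small $\dl$, and three quarters of the levels $k\le N$, with probability $1-C\ep$ there is a forked box of level $k$ within time $5q^{-k}$ after $J$.

\hd{Proof} Let $z$ be a common point of the geodesics just before $J$. By Lemma 8 and (J2), three quarters of the levels are regular for $z$ with probability $1-C\ep$. At a regular level the box of $z$ is open. It also has the following property $\Phi$: there are points $z_1,z_2$ at time $3$ with
\[ D(z_1)\ne D(z_2),\qquad\M(0,2;z_i)+g^i(z_i)\ge\beta_i-K. \]
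Points on the two geodesics will do.

After the simple planting in an open box with property $\Phi$ we have $e_i(z_i)\le8K$. So $\Gamma(1)\ge10K$ and $\Gamma(3)\le8K$. By monotonicity of $\Gamma$ this can happen for at most two boxes of the level. Hence by (\ref{plant})
\begin{equation}\label{count}
\sum_{\text{boxes of level }k}P(\Phi,\text{ open})\le C_1,
\end{equation}
where $C_1$ depends only on $\ep$.

Let $I$ be a thin layer at the top of a box. Consider the local problem in $I$ whose data are $f$ and $g^i$ restricted to $[-n_0,n_0]$ and whose paths are confined to the box. Suppose that the box is that of $z$, the level is regular, and the box is not forked. Then the data oscillate by at most $K$, and at the middle of $I$ the local problem has $\Gamma=0$ and $\Lambda\le\eta$. Given all weights except those of the box in $I$, this has probability at most $\ep/C_1$. To see this, take $I$ so thin that the confinement is unlikely to matter, and then choose $\eta$ by Lemma 9. Now sum over the boxes using (\ref{count}).

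\subsection{Decoupling}

For a problem let $\Theta[W]=\sum_s\Theta_s[W]$, the sum being over all steps. Let $W$ be a Lipschitz function, with $|W|\le1$, of scaled differences of the final heights at finitely many endpoints.

\hd{Lemma 11} Suppose that two problems both have $P(J\le T/2)\le\ep$, and let $\Theta,\Theta'$ be their functionals. Then
\[ \limsup_{\dl\to0}\big|E\Theta[W]-E\Theta'[1]\,EW\big|\le C\ep. \]

\hd{Proof} We pass to subsequences freely. For a layer $I$ let $\mathcal O_I$ be the $\sigma$-field of the weights outside $I$.

\st{Step 1: domination} Let $R=\dl^{-1/2}$. Replace $\Theta_s$ by its average over the translates of $f_{s-1}$ by $0,\dots,R-1$ sites. By stationarity $E\Theta[W]$ is unchanged. Let $V_s$ be the same average of $I_s(|dZ|)$, in unscaled units, and let $\Theta_I=\sum_{s\in I}\Theta_s[1]$. By (\ref{tv}), for $I=(s',s'']$,
\[ 2c_0\,E[\Theta_I\mid\mathcal O_I]\le E[V_{s''}-V_{s'}\mid\mathcal O_I]. \]
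By Lemma 2, all relevant increments of the $f_s$ over $R$ sites equal $(\rho+o(1))R$, except with probability $O(\dl^p)$ for every $p$. We ignore this event, since $\Theta$ and $V$ are bounded by powers of $1/\dl$. So $V_s\le3\rho$, and during the $R$ sweeps only sites of scaled slack $o(1)$ affect $H_i$.

If $\Gamma(s)>\eta$ then $Z$ stays constant and $V_s=0$. If $\Lambda(s)>\eta$ then no move changes both $H_1$ and $H_2$, and $V_s=2\rho+o(1)$. So by Lemma 9, for a fixed layer and with $C_*=\rho/c_0$,
\begin{equation}\label{dom}
E[\Theta_I\mid\mathcal O_I]\le C_*P(J\in I\mid\mathcal O_I)+o(1)\quad\text{in }L^1.
\end{equation}
(The first layer includes $J=0$, and there we use $V_0\ge0$.) For every layer, however thin, $E[\Theta_I\mid\mathcal O_I]\le C$.

Let $s$ be a step in a layer $I$ of level $k$. The rest of $I$ is a union of at most $q$ layers of each level $l>k$, none containing $s$. Each fails to be $q^{-cl}$-quiet with probability $O(q^{-pl})$, and this event is determined outside the level $l$ layer that contains $s$. Summing over all layers and levels, we get, with a smaller $c$,
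\begin{equation}\label{quiet}
\lim_{k\to\infty}\limsup_{\dl\to0}\sum_{I\text{ of level }k}E[\Theta_I;\ I\text{ is not }q^{-ck}\text{-quiet}]=0.
\end{equation}

\st{Step 2: a martingale} Put
\[ r(I)=C_*\wedge\frac{E[\Theta_I\mid\mathcal O_I]}{P(J\in I\mid\mathcal O_I)}, \]
and let $r_k=r(I)$ for the level $k$ layer containing $J$. By (\ref{dom}), $E[r_k\Phi;\,J\in I]=E[\Theta_I\Phi]+o(1)$, uniformly over $\mathcal O_I$-measurable $|\Phi|\le1$. Hence for $k'>k$
\[ E(r_{k'}-r_k)^2=Er_{k'}^2-Er_k^2+o(1). \]
So $\lim_\dl Er_k^2$ increases to a limit, and $\sup_{k'>k}\lim_\dl E(r_{k'}-r_k)^2\to0$ as $k\to\infty$.

By (T) and (\ref{quiet}), in the terms with $s\in I$ we may replace $W$ by its value when the layer $I$ is deleted. That value is $\mathcal O_I$-measurable. Therefore
\begin{equation}\label{rk}
\lim_{k\to\infty}\limsup_{\dl\to0}\big|E\Theta[W]-E[r_kW]\big|=0.
\end{equation}
It remains to show that $r_k$ is close to a constant, the same for both problems.

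\st{Step 3: planting a junction} Take $n_0,n,K,\eta$ from Lemma 10, and put $a=1000K$ and $y_\pm=\pm(n_0+1)$. In a forked box prescribe the following event $G$, listed from bottom to top:
\begin{enumerate}
\item[(i)] two gates of height $a$ at $0$;
\item[(ii)] an ordinary layer with a fixed modulus of continuity, whose crossing values from $0$ to $y_\pm$ lie in fixed intervals of length $\eta/100$;
\item[(iii)] a gate of height $a$ at $y_-$, and then one of height $a+10K$ at $y_+$;
\item[(iv)] a spike of height $b\in[K,20K]$ at $y_-$;
\item[(v)] a very quiet thin layer with a fixed modulus of continuity.
\end{enumerate}
The tolerances are chosen last, so small that they contribute errors much less than $\eta$.

Let $\zeta$ be the average of $D(\pm n_0,2)$ and $g^*=\max(g^1,g^2-\zeta)$. There are two routes from $0$ to the top, through $y_-$ and through $y_+$. Choose $b$ from a finite set so that their values, with terminal data $g^*$, differ by at most $\eta/10$. The choice depends on (v) and on the weights outside the layer of the box. The event $G^\circ$ described by (i)--(iii) depends on neither. By Lemma 7 the conditional probability of $G$ is at least some $c_1>0$ that depends only on $\ep$.

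Since the box is open, a nearly optimal path collects two thirds of both gates in (i) and of one gate in (iii). It cannot collect both gates in (iii), which are thin and far apart. The function $D$ is nondecreasing. So near $y_-$ we have $g^1=g^*$ and $g^2-\zeta\le g^*-\eta/2$, and near $y_+$ the roles are exchanged. We conclude:
\begin{quote}
$(*)$ A path to endpoint $i$ with slack at most $\eta/10$ collects two thirds of both gates in (i) and of the $i$th gate in (iii), and stays in the box in between.
\end{quote}
Let $z_0$ be the pivot of the first gate in (i), and $z_1,z_2$ the pivots in (iii). The junction lies after the pivot of the second gate in (i) and before (iii). In particular the events ``forked and $G$'' are disjoint for different boxes of one level.

\st{Step 4: locality} Let the box have level $k$ and let $k'$ be much larger. The \textit{inner problem} has source $z_0$, endpoints $z_1,z_2$, and paths confined to the box. Let $I$ be the level $k'$ layer containing its junction $J^{\rm in}$. Let $Q$ be the event that $I$ is $q^{-ck'}$-quiet, with the origin at the center of the box. Define
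\[ r^{\rm in}=C_*\wedge\frac{E[\Theta^{\rm in}_I1_Q\mid\mathcal O_I]}{P(J^{\rm in}\in I,\,Q\mid\mathcal O_I)}. \]
This is a function of the weights of the box in (i)--(iii). Its law given $G^\circ$ is the same for all boxes of level $k$ and for both problems. Let $m$ be a median of this law.

Suppose that the box is forked and $G$ occurs. Then $J=J^{\rm in}$. By (T) we may assume that $I$ is quiet and that the profiles next to it are H\"older, at a cost in probability that vanishes as $k'\to\infty$. Replace $I$ by any quiet layer, and possibly translate and split a site as in the definition of $\Theta_s$. An optimal path then enters and leaves $I$ at points whose original slack is below $\eta/10$. By $(*)$ its parts before and after $I$, which are geodesics for the original weights, use $z_0$ and $z_i$ and stay in the box. So on $Q$ the full and the inner problem have the same sets $\Sigma_x$ and the same event $\{J\in I\}$.

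By (T) and (\ref{quiet}), removing $Q$ changes the numerators and denominators of the full problem by amounts whose total expectation over $I$ tends to $0$. Hence, as $\dl\to0$ and then $k'\to\infty$,
\begin{equation}\label{loc}
P(\text{forked},\ G,\ |r_{k'}-r^{\rm in}|>\ep/2)\to0.
\end{equation}

\st{Step 5: conclusion} Choose $k_0$ so that, for both problems, the error in (\ref{rk}) is below $\ep$ and $\lim_\dl E(r_{k'}-r_{k_0})^2\le c_1\ep^3$ for all $k'>k_0$. Choose a much larger level $k$ at which Lemma 10 holds for both problems. Except with probability $\ep$, the forked box lies in a fixed compact set and, by (J2), in the same level $k_0$ layer as $J$. Then take $k'$ large.

For a box let $\Phi$ be the event that $r(I)\le m-\ep$, where $I$ is the level $k_0$ layer containing the box. It is determined outside the layer of the box. By (\ref{plant}), (\ref{loc}) and disjointness,
\begin{align*}
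P(r_{k_0}\le m-\ep)&\le C\ep+\sum_{\rm boxes}P(\Phi,\text{ forked})\\
&\le C\ep+\frac2{c_1}\sum_{\rm boxes}P(\Phi,\text{ forked},\ G,\ r^{\rm in}\ge m)\\
&\le C\ep+\frac2{c_1}P(r_{k'}-r_{k_0}\ge\ep/2)+o(1)\le C'\ep.
\end{align*}
The same bound holds for $P(r_{k_0}\ge m+\ep)$. So $E|r_{k_0}-m|\le C\ep$ for both problems, and the lemma follows from (\ref{rk}).

\subsection{Brownian Invariance}

\hd{Proposition} Let $\M$ be a subsequential limit of $\M_\dl$. There is $\varsigma^2\ge\rho^2$ with the following property. Let $B$ be an independent two-sided Brownian motion with variance $\varsigma^2$ and any drift $\la$, and put $B'(y)=\max_x\{B(x)+\M(x,0;y,u)\}$. Then $B'-B'(0)$ has the law of $B$, and $EB'(0)=u\la^2/4$. Moreover $\Delta(\rho,\la\dl)/\Delta(\rho,\dl)\to\la$ as $\dl\to0$, for each $\la>0$.

\hd{Proof} By Lemma 11 and (J1), along a further subsequence there is a constant $\theta\ge0$ such that, for every problem, $E\Theta[W]-\theta EW\to0$ as $\dl\to0$ and then $T\to\infty$.

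Take a flat source of slope $\rho'=\rho+\la\dl$, lattice endpoints $y_1<\dots<y_k$ at scaled time $T$, and real $\alpha_l$ with sum zero. In unscaled variables let
\[ W=\exp\Big\{i\dl\sum_l\alpha_l(H_l-\rho'y_l)\Big\},\qquad\chi(y_1)=EW,\qquad a=\dl\alpha_1\rho'. \]
Sum (\ref{id}) over $s$ for $\beta=\partial_1W\,dH_1$. The term at the final time is exactly $e^{ia}\chi(y_1+1)-\chi(y_1)$. At time $0$ the value $H_1$ increases by $\rho'$, and $W$ changes by at most $C\dl$ times the variations of the $H_l-H_1$. These have mean $EV_0\le EV_{T/2}$, which is small by (J1). So the term at time $0$ is $ia\chi+o(\dl^2)$. The right side of (\ref{id}) sums to
\[ -\dl^2\alpha_1\sum_{l>1}\alpha_l\,E\Theta^{1l}[W]=\dl^2\alpha_1^2\theta\chi+o(\dl^2). \]
Here $o(\cdot)$ refers to $\dl\to0$ followed by $T\to\infty$. Since $e^{-ia}(1+ia)=1+a^2/2+O(a^3)$,
\[ \chi(y_1+1)=\big(1+\tfrac12\dl^2\alpha_1^2\varsigma^2\big)\chi(y_1)+o(\dl^2),\qquad\varsigma^2=\rho^2+2\theta. \]
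The error is uniform while the scaled distance from $y_1$ to $y_2$ is bounded below, and it is always $O(\dl^2)$. Move $y_1$ to $y_2$ and use induction on $k$. We find that the increments of the flat profile of $\M$ converge, as $T\to\infty$, to those of $B$.

By (\ref{cone}) and Lemma 6(b), evolution for time $u$ commutes with this limit. So $B$ is invariant. Pass to a subsequence on which the convex functions
\[ \dl\tau\,[\,j(\rho+\la\dl)-j(\rho)+v\la\dl\,] \]
converge to some $j_\infty(\la)$. By Lemma 4 the mean of the flat profile at $0$ is $Tj_\infty(\la)+o(T)$. Its increase over time $u$ tends to $EB'(0)$. Hence $EB'(0)=uj_\infty(\la)$.

Fix $\eta$. With the prime denoting evolution for time $u$, let
\[ \Psi=(B+\eta x)'(0)+(B-\eta x)'(0)-2B'(0)\ge0. \]
Its mean is $u[j_\infty(\la+\eta)+j_\infty(\la-\eta)-2j_\infty(\la)]$. By (\ref{thin}), except with probability $O(u^p)$ it depends only on $B$ on $[-u^c,u^c]$. On that interval the Cameron--Martin density between two fixed drifts is $1+o(1)$, again except with probability $O(u^p)$. As $\Psi\ge0$, dividing by $u$ and letting $u\to0$ shows that the second difference does not depend on $\la$. So $j_\infty$ is quadratic. The definition of $\tau$ gives $j_\infty(\la)=\la^2/4$. This holds along every subsequence, which gives the last assertion.

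\section{Identification of the Limit}

We use the following facts about the directed landscape $\cL$ and the parabolic Airy line ensemble $\cP_1>\cP_2>\cdots$. Here $\cP_1(y)=\mathcal A(y)-y^2$, the ensemble $\cP_i(y)+y^2$ is stationary, and Brownian motions have variance $2$.
\begin{enumerate}
\item[(L1)] $\cL$ is translation invariant, has independent layers and obeys the composition rule. In law $\cL(0,0;y,s)=s^{1/3}\cP_1(s^{-2/3}y)$. For $0\le s<t\le1$ \cite[Cor.~10.7]{DOV},
\[ \Big|\cL(x,s;y,t)+\frac{(y-x)^2}{t-s}\Big|\le\xi\,(t-s)^{1/3}\log^2\frac{4+|x|+|y|}{t-s}. \]
\item[(L2)] $\cL$ preserves the increments of Brownian motion with any drift $\la$ \cite{MQR,NQR}. By (L1) the mean growth rate is $\la^2/4$.
\item[(L3)] $\cL$ and its geodesics are limits of exponential last passage percolation and its geodesics \cite{DV}.
\item[(L4)] Given $\cP_2$ and the values of $\cP_1$ outside an interval, $\cP_1$ is a Brownian bridge on it conditioned to stay above $\cP_2$ \cite{CH}.
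\item[(L5)] On a fixed interval the increments of $\cP_1$ have a bounded density with respect to Wiener measure. The law of $(\cP_1,\cP_2)$ there is at most a constant times that of two Brownian bridges, independent given their random endpoints, restricted to the event that they do not meet \cite[Cor.~1.3, Thm.~1.8]{D}.
\end{enumerate}

Let $\M$ be a limit as in the Proposition and define $\beta$ by $2\beta^3=\varsigma^2$. Replacing $\M$ by $\beta^{-2}\M(\beta x,s;\beta y,t)$, we may assume that $\varsigma^2=2$. Then $\M$ satisfies (L2). We show that $\M(0,0;\cdot,1)$ has the law of $\cP_1$.

\subsection{Thin Layers Acting on Brownian Bridges}

Let $f'$ denote the result of applying to $f$ a layer of thickness $u$ of either $\M$ or $\cL$. Put $\ell=u^{2/3}$ and $\kappa=[u^{-1/200}]$. Call a quantity \textit{negligible} if it is $O(u^p)$ for every $p$. By the Proposition and (L1), both models satisfy (\ref{thin}) with $w=\ell$.

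Suppose that $|f(x)-f(y)|\le\kappa\sqrt\ell+|x-y|/(2\sqrt\ell)$ in the relevant range. This will hold below off a negligible event. Then $|f'-f|\le2\kappa\sqrt\ell$, and the paths that matter for $f'(y)$ stay within $r=50\kappa\ell$ of $y$. Both models are limits of lattice models, in which paths in disjoint strips are independent, and total variation distance does not increase under weak limits. (For $\cL$ compare \cite[Prop.~3.5]{DDV}.) So, with negligible errors, we may treat $f'(y)-f(y)$ as a bounded function of the increments of $f$ and of the layer within distance $r$ of $y$, disjoint parts of the layer being independent.

Let $R'=\kappa^5\ell$ and $R=2\kappa R'$.

\hd{Lemma 12} Let $B$ be a Brownian motion with $B(0)=0$. The joint laws of $B(R)$ and $B'|_{[R',R-R']}$ under $\M$ and under $\cL$ are at negligible total variation distance.

\hd{Proof} Let $b=10r$, $\theta_0=\kappa^{-2}\ell^{-1/2}$ and $Y=B'(0)-B(-b)$. For real $|\theta|\le\theta_0$ tilt the measure by $e^{\theta Y}$, and write
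\[ Y=[B'(0)-B'(-b/2)]+[B'(-b/2)-B(-b/2)]+[B(-b/2)-B(-b)]. \]
Under the tilt $B$ has drift $2\theta$ on $[-b,-r]$. So the last bracket has mean $\theta b$, and by (L2) the middle one has mean $u\theta^2$. For the first, multiply the tilt by the independent factor $e^{\theta\bar Y}$, where $\bar Y=B(-b)-B'(-2b)$. The total tilt is then $e^{\theta(B'(0)-B'(-2b))}$, and $B'$ is Brownian. So the first bracket has mean $\theta b$. Integrating in $\theta$, we get up to negligible errors
\begin{equation}\label{airy}
Ee^{\theta Y}=e^{b\theta^2+u\theta^3/3},\qquad Ee^{\theta\bar Y}=e^{b\theta^2-u\theta^3/3}.
\end{equation}
Both sides are analytic and bounded for complex $|\theta|\le\theta_0$. By the two-constants theorem (\ref{airy}) holds, with negligible errors, for complex $|\theta|\le\theta_0/2$.

Let $U=B'(R')$ and $U'=B(R)-B'(R-R')$. Let $\Psi$ be any function of the increments of $B'$ on $[R',R-R']$ with $|\Psi|\le1$. Add $B(0)-B'(-b)$ to $U$, and add $B'(R+b)-B(R)$ to $U'$. The added terms are independent of each other and of $(U,\Psi,U')$, and they are distributed as $\bar Y$ and $Y$. The sums are increments of the Brownian motion $B'$. Dividing by (\ref{airy}), we see that $E[\Psi e^{i\alpha U+i\alpha'U'}]$ is the same for both models, up to a negligible error, when $|\alpha|,|\alpha'|\le\theta_0/2$.

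Each of $U,U'$ contains an independent Gaussian summand of variance $2(R'-r)$. So the transform is at most $e^{-(\alpha^2+\alpha'^2)(R'-r)}$ in modulus. Since $R'\theta_0^2=\kappa$, its integral over the remaining frequencies is negligible. The bounds are uniform in $\Psi$, and $|U|,|U'|\le1$ off a negligible event. Fourier inversion gives the lemma.

\hd{Lemma 13} Let $g$ be any function on a unit interval, bounded above and possibly taking the value $-\infty$, and let $u\le a\le\kappa^{-3}$. The probability that some $x$ in the interval has
\[ \cP_1(x)+g(x)\ge\sup(\cP_1+g)-a\quad\text{and}\quad\cP_1(x)-\cP_2(x)\le a \]
is at most $C\kappa^6a^3$.

\hd{Proof} By stationarity, absorbing the parabola into $g$, we may take the interval to be $[0,1]$. Use (L5) on $[-1,2]$ and condition on the endpoints. The half sum $S$ and the half difference $N$ of the two bridges are independent bridges. On the event, $N\ge0$ on $[-1,2]$ and $N(x)\le a$. Therefore $x$ maximizes $S+g$ to within $2a$.

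Divide $[0,1]$ into cells of length $(\kappa a)^2$. Suppose that a cell contains a point maximizing $S+g$ to within $2a$. Adding to $S$ a trapezoid of height $3a$ over this cell confines the maximum to the cell and its neighbors. The Cameron--Martin density of this change is at most $2$ off a negligible event. So the expected number of such cells is bounded.

For a given cell, $N(x)\le a$ implies $N\le2\kappa^2a$ at its center, off a negligible event. By the reflection principle, a bridge on $[-1,2]$ stays positive and is below $z$ at a given point of $[0,1]$ with probability at most $Cz^3$, uniformly in its endpoints. Independence of $S$ and $N$ finishes the proof.

\subsection{Exchanging the Layers}

Take $\cL$ and $\M$ independent. Fix finitely many $y_i,c_i$, and put
\[ g_s(x)=\max_i\{\M(x,s;y_i,1)+c_i\},\qquad H_s=\max_x\{\cL(0,0;x,s)+g_s(x)\}, \]
where $g_1$ equals $c_i$ at $y_i$ and $-\infty$ elsewhere. Let $\phi$ be Lipschitz and constant near $\pm\infty$. We claim that for every $s_0>0$
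\begin{equation}\label{step}
E\phi(H_{s+u})-E\phi(H_s)=o(u)\quad\text{uniformly for }s_0\le s\le1-u.
\end{equation}
Both variables have the form $\max(f'+g)$, where $f=\cL(0,0;\cdot,s)$ and $g=g_{s+u}$, and the layer is taken from $\cL$ or from $\M$. By (L1) and Lemma 6(b), restricting $g$ to $[-\kappa,\kappa]$ causes a negligible error. We do so and condition on $g$. Realize $f$ as the top line of a rescaled Airy line ensemble with second line $f_2$.

Divide the line into $\kappa$ classes. Class $i$ consists of the points within $R'$ of the grid $2R'i+R\mathbf Z$. For a set $S$ of classes let $\phi_S$ be $\phi$ of the maximum of $f'+g$ off these classes. Rank the classes by their maxima. For a set $S_0$ of $500$ classes,
\[ \sum_{S\subset S_0}(-1)^{|S|}\phi_S=0 \]
unless $S_0$ consists of the top $500$ classes. Indeed, a class that ranks below one outside $S_0$ never matters. For a uniformly chosen $S_0$ the exception has probability $O(u^2)$. So it suffices to show that $E\phi_S$ is the same for the two models up to $o(u)$ when $S$ is not empty.

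Take the grid of one class in $S$. The remaining points lie in the windows between consecutive grid points, at distance at least $R'$ from their ends. Condition on $f_2$ and on the values of $f$ on the grid. Call a window \textit{good} if $f$ at both its ends exceeds the maximum of $f_2$ on it by $\kappa\sqrt R$. On the other windows replace $f'$ by the value of $f$ at the left end.

By (L4), on the good windows $f$ consists of independent Brownian bridges, the conditioning having negligible effect. By (L5) the increment of $f$ over a window has a density, bounded in $L^2$, with respect to that of $B$. So by Lemma 12 and the independence of separated parts of the layer, the modified $\phi_S$ has the same mean in the two models, up to a negligible error.

Off a negligible event the modification changes the maximum by at most $a=10\kappa\sqrt R$. It changes nothing unless some point has $f-f_2\le a$ and maximizes $f+g$ off $S$ to within $a$. Apply Lemma 13 on each of $O(\kappa)$ unit intervals. The error is at most
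\[ C\kappa^7a^4\le C\kappa^{23}u^{4/3}=o(u). \]
This proves (\ref{step}).

Summing (\ref{step}) gives $E\phi(H_1)=E\phi(H_{s_0})$. Letting $s_0\to0$, we find that $\max_i\{\cP_1(y_i)+c_i\}$ and $\max_i\{\M(0,0;y_i,1)+c_i\}$ have the same law. As the $y_i$ and $c_i$ are arbitrary, the two processes have the same law. Undoing the normalization,
\begin{equation}\label{final}
\M(0,0;y,1)=\beta^2\,\cP_1(y/\beta)\quad\text{in law.}
\end{equation}

\subsection{Proof of Parts (2) and (3)}

Given $v$, let $\rho=\gamma'(v)$ and define $\dl_m$ by $\tau(\dl_m)=m$. By the Proposition $\Delta(\rho,\dl)=\dl^{1+o(1)}$, so $\dl_m=m^{-1/3+o(1)}$. Every subsequence has a further one along which (\ref{final}) holds for some $\beta>0$. Moments converge by Lemma 6(a), so $\dl_m\sigma_m\to\beta^2$. With $\ell_m=\sigma_m^{1/2}\dl_m^{-3/2}$ we have $\dl_m^2\ell_m\to\beta$. In these units the limit is $\cP_1$ whatever the subsequence. With (\ref{odb}) this proves part (2).

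If $j(\rho)=\rho$, then (\ref{odb}) gives $h_t(0)-\rho t=\max_xL^\rho(0,0;x,t-x)$ in law. By Lemma 6(b) the maximum is attained at a bounded scaled position. There the scaled time tends to $1$, because $\dl^{-2}=o(\tau)$. So $(h_t(0)-\rho t)/\sigma_m$ converges in law to $\max_y\cP_1(y)$, whose distribution function is $F_1(2^{2/3}s)$ \cite{J2,CQR}. This proves part (3).

\medskip
\textit{Remark 1}. All paths between two given points use the same number of sites. So parts (1) and (2) hold for a density bounded below on any bounded interval. Changing signs gives the corresponding first passage statements.

\textit{Remark 2}. The lower bound on the density was used only in (\ref{tv}). If $-\omega$ is exponential with mean $1$, then $\mu(du)=\mu(-\infty,u]\,du$, and equality in (\ref{tv}) with $c_0=1$ would give $\varsigma^2=\rho^2+2\rho$. This is the variance of the $M/M/1$ waiting time with mean $\rho$, which is the stationary increment in that solvable case.

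\textit{Remark 3}. We expect that $\sigma_m\sim cm^{1/3}$. This would follow if $\theta$ were shown not to depend on the subsequence and $j''(\rho)$ to exist and be positive. The compactness argument of \S3.4 gives no rate, and we have proved neither.

\end{document}
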